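\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathrm{Sym}(n)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ok}{\overline{k}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title[Critical curvature integrals and the arrival time]{Critical curvature integrals and the third derivatives of the arrival time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a monotonicity formula for curvature integrals of critical order. It shows that the $L^{n+1-k}$ norm of the curvature of an embedded $k$-convex mean curvature flow in $\R^{n+1}$ never exceeds a fixed multiple of its initial value, even after singularities. For these flows, this answers the curvature control question of Gianniotis and Haslhofer \cite{GH} with the optimal exponent for every $k$. When $k\le n-1$, the formula also applies to immersed hypersurfaces and to fully nonlinear flows by concave or convex speeds. From its dissipation term we deduce that the arrival time of every smooth, bounded, strictly mean convex domain lies in $W^{3,2}$, and in $W^{3,n+2-k}$ if the boundary is $k$-convex. For $k\ge2$, the exponent in the corresponding estimate cannot be increased.
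\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$. We study families of immersions $X:M^n\times[0,T)\to\R^{n+1}$ which satisfy
\begin{equation}\label{eq:flow}\tag{F}
\partial_tX=-F(A)\nu ,
\end{equation}
where $\nu$ is a unit normal and $A$ is the Weingarten tensor. We write $\kappa_1\le\dots\le\kappa_n$ for the eigenvalues of $A$, $H$ for its trace, and $M_t$ for the hypersurface at time $t$. The main example is \emph{mean curvature flow}, $F=H$. A hypersurface is \emph{$k$-convex} if $\kappa_1+\dots+\kappa_k>0$. The case $k=n$ is strict mean convexity.

Let $\Sym$ be the space of symmetric $n\times n$ matrices. By a \emph{speed} we mean a smooth function $F:\Gamma\to(0,\infty)$, defined on an open, convex, $O(n)$-invariant cone $\Gamma\subset\{W\in\Sym:\tr W>0\}$, which is $O(n)$-invariant, homogeneous of degree one, has positive definite derivative $\dot F$, and is either concave or convex. A matrix is \emph{cylindrical of rank $j$} if it is a positive multiple of an orthogonal projection of rank $j\ge1$. These matrices are the curvatures of the cylinders $S^j_r\times\R^{n-j}$. A \emph{$q$-pinching cone} is a closed, $O(n)$-invariant cone $\Gamma_0$, with $\Gamma_0\setminus\{0\}\subset\Gamma$, which contains no cylindrical matrix of rank less than $q$. For example, uniform $k$-convexity excludes the cylinders of rank less than
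\[
q=n+1-k .
\]

\subsection{Integral curvature estimates}

Gianniotis and Haslhofer \cite[Question 1.1]{GH} asked whether the integrals $\int_{M_t}|A|^s\,d\mu$ can be controlled as a mean curvature flow approaches a singularity. On $S^q_r\times\R^{n-q}$, this integral is proportional to $r^{q-s}$ per unit volume of the axis. So the critical exponent for $k$-convex flows is $s=q$. For $k\ge2$, thin tubes which collapse onto a round $(k-1)$-sphere rule out any larger exponent.

Bounds for $s<q$ were proved by Head \cite{Head} for $k=2$ and by Cheeger, Haslhofer and Naber \cite{CHN} for all $k$. Gianniotis and Haslhofer reached the critical exponent for embedded two-convex flows, using canonical neighbourhoods and the {\L}ojasiewicz inequality of Colding and Minicozzi \cite{CM15}. Du \cite{Du} extended this to flows with neck and conical singularities. Huang and Jiang \cite{HJ} proved the $L^1$ bound for all closed embedded surfaces in $\R^3$, and remarked that their neck decomposition should also give it for mean convex hypersurfaces. Fang and Li \cite{FL} obtained sharp volume estimates for the singular set of $k$-convex flows. We know of no proof of the critical bound for $3\le k\le n-1$. Moreover, the approaches to the critical exponent just described all rest on the Gaussian monotonicity formula, which is not available for fully nonlinear speeds.

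Our first result is that a suitable integral of critical order is monotone.

\begin{thm}[Monotonicity formula]\label{thm:mono}
Fix $q\in\{2,\dots,n\}$, a speed $F$ and a $q$-pinching cone $\Gamma_0$. There are a constant $C=C(n,F,\Gamma_0)$ and an $O(n)$-invariant function $\Phi$, homogeneous of degree $q$ and satisfying $C^{-1}|W|^q\le\Phi(W)\le C|W|^q$ on $\Gamma_0\setminus\{0\}$, with the following property. Every compact solution of \eqref{eq:flow} whose curvature lies in $\Gamma_0$ satisfies
\[
\frac{d}{dt}\int_{M_t}\Phi(A)\,d\mu\le-\frac1C\int_{M_t}|A|^{q-2}|\nabla A|^2\,d\mu .
\]
Consequently, after increasing $C$,
\begin{equation}\label{eq:main}
\sup_{t<T}\int_{M_t}|A|^q\,d\mu+\int_0^T\!\!\int_{M_t}|A|^{q-2}|\nabla A|^2\,d\mu\,dt\le C\int_{M_0}|A|^q\,d\mu .
\end{equation}
\end{thm}

For mean curvature flow, one may take $\Phi=H^q(1+|A|/H)^p$ with $p$ large. The linear, scale invariant form of \eqref{eq:main} and the gradient term appear to be new even for two-convex mean curvature flow.

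The proof adapts the mechanism behind Langford's pinching principle \cite{La}, which in turn builds on Huisken's $L^p$ method \cite{Hu84} and on \cite{BH}. That mechanism has two parts. Convex functions of curvature are subsolutions of the linearized flow, with a gradient term that is coercive away from rank one. And the tensor $A\otimes A^2-A^2\otimes A$, which is a divergence by Simons' identity, vanishes only at cylindrical points. This gives a Poincar\'e inequality for functions supported away from those points.

In our problem, the term to be controlled is (for mean curvature flow) $R=q|A|^2-H^2$. The cylindrical estimates \cite{HS,La} give $R\le\varepsilon H^2+C_\varepsilon$, which is not enough at the critical exponent. We observe that, for this particular function, the Poincar\'e inequality remains true \emph{up to and including the cylindrical points} (Proposition \ref{prop:poincare}). Indeed, $R$ is negative at the cylinders of rank greater than $q$, while at those of rank $q$ it agrees to first order with a contraction of Simons' tensor. No iteration or blow-up argument is then needed.

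\begin{cor}\label{cor:examples}
The estimate \eqref{eq:main} holds for compact immersed solutions in each of the following cases.
\begin{enumerate}
\item $F=H$ and $\kappa_1+\dots+\kappa_k\ge\beta H>0$ on $M_0$, where $k\le n-1$. Here $q=n+1-k$ and $C=C(n,\beta)$.
\item $F$ is concave and extends continuously by zero to $\partial\Gamma$, the trace is positive on $\overline\Gamma\setminus\{0\}$, and the least rank $q$ of a cylindrical matrix in $\Gamma$ is at least two. Here $C$ depends only on $n$, $F$ and $\max_{M_0}H/F$.
\end{enumerate}
If $q=n-1$ and $M^n$ is connected, then the intrinsic diameter of $M_t$ is at most $C\int_{M_0}|A|^{n-1}d\mu$ for every $t$.
\end{cor}

\begin{proof}
In case (1), the closed convex cone $\{\kappa_1+\dots+\kappa_k\ge\beta H\ge0\}$ is preserved by the tensor maximum principle. Since $k\le n-1$, its only trace-free element is $0$, so it is a $q$-pinching cone. In case (2), equation \eqref{eq:evolve} below and the maximum principle show that $\max H/F$ does not increase. For each $c>0$, the set $\{W\in\overline\Gamma:\tr W\le cF(W)\}$ is a $q$-pinching cone. The last statement follows from Topping's inequality $\operatorname{diam}M\le C(n)\int_M|H|^{n-1}d\mu$ \cite{To}.
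\end{proof}

Case (2) includes the speeds $\sigma_j^{1/j}$ and $\sigma_j/\sigma_{j-1}$ on the G{\aa}rding cone, for $j\ge2$, with $q=j$. For $n\ge3$, it also includes the Euclidean two-convex flow of Brendle and Huisken \cite{BH}, with $q=n-1$. That flow therefore has bounded intrinsic diameter.

\subsection{Flow through singularities}

Now let $\Omega\subset\R^{n+1}$ be a bounded domain whose boundary is smooth and strictly mean convex. The level set flow \cite{CGG,ES} of $\partial\Omega$ is given by $M_t=\{u=t\}$, where the \emph{arrival time} $u$ is the viscosity solution of
\begin{equation}\label{eq:arrival}
|Du|\operatorname{div}\Big(\frac{Du}{|Du|}\Big)=-1\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
The singular set is $\Sigma=\{Du=0\}$. Integrals over $M_t$ will be taken over $M_t\setminus\Sigma$. Recall that $\partial\Omega$ is \emph{$\alpha$-noncollapsed} if each of its points admits interior and exterior tangent balls of radius $\alpha/H$ \cite{SW,An12}. By compactness, this holds for some $\alpha>0$.

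For embedded flows, the inscribed curvature makes up for the degeneracy of the gradient term at rank one. This allows us to include the case $q=1$.

\begin{thm}\label{thm:weak}
Fix $k\in\{1,\dots,n\}$ and set $q=n+1-k$. Suppose that $\partial\Omega$ is $\alpha$-noncollapsed and satisfies $\kappa_1+\dots+\kappa_k\ge\beta H>0$. Then each of the quantities
\[
\sup_{t\ge0}\int_{M_t}|A|^q\,d\mu,\quad\ \int_0^\infty\!\!\int_{M_t}H^{q-2}|\nabla A|^2\,d\mu\,dt,\quad\ \sup_{r>0}\frac{|\{|Du|\le r\}|}{r^{q+1}}
\]
is at most $C(n,\alpha,\beta)\int_{\partial\Omega}H^q\,d\mu$.
\end{thm}

When $k=n$, one may take $\beta=1$, so the theorem covers all of the domains under consideration. Since $Du$ is Lipschitz, the third bound shows that the $r$-neighbourhood of $\Sigma$ has volume $O(r^{q+1})$. This recovers a spatial form of the estimate in \cite{FL}.

\subsection{The arrival time}

Equation \eqref{eq:arrival} is degenerate elliptic, and the regularity of its solutions has been studied extensively. Evans and Spruck \cite{ES} showed that $u$ is Lipschitz. For convex domains, Huisken \cite{Hu93} showed that $u$ is $C^2$, \v{S}e\v{s}um \cite{Se} showed that it need not be $C^3$, and Huang and Zhu \cite{HZ} recently found its optimal H\"older regularity. For mean convex domains, Colding and Minicozzi proved that $u$ is twice differentiable with bounded Hessian \cite{CM16}. They also characterized the flows for which the Hessian is continuous \cite{CM18}; an example of Ilmanen, discussed there, shows that it need not be. To our knowledge, no integrability of third derivatives across the singular set was known in this generality.

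\begin{thm}\label{thm:sobolev}
The arrival time of a bounded domain with smooth, strictly mean convex boundary belongs to $W^{3,2}(\Omega)$. Under the hypotheses of Theorem \ref{thm:weak}, it belongs to $W^{3,q+1}(\Omega)$, and for each $\theta>0$,
\begin{equation}\label{eq:sobolev}
\int_{\{u\ge\theta|Du|^2\}}|D^3u|^{q+1}\,dx\le C(n,\alpha,\beta,\theta)\int_{\partial\Omega}H^q\,d\mu .
\end{equation}
\end{thm}

The exponent in \eqref{eq:sobolev} is optimal in the following sense.

\begin{prop}\label{prop:sharp}
Fix $k\in\{2,\dots,n\}$ and set $q=n+1-k$. There are positive constants $\alpha,\beta,c,\tau$ and smooth bounded convex domains $\Omega_\ell$, $\ell\ge2$, which satisfy the hypotheses of Theorem \ref{thm:weak} and have $c\le H\le c^{-1}$ on their boundaries, such that their arrival times $u_\ell$ satisfy
\[
\lim_{\ell\to\infty}\frac1{|\partial\Omega_\ell|}\int_{\{u_\ell\ge\tau\}}|D^3u_\ell|^s\,dx=\infty\qquad\text{for every }s>q+1 .
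\]
\end{prop}

For $s=q+1$, the same quotient is bounded, by \eqref{eq:sobolev} with $\theta=\tau c^2$. The proposition concerns the estimate. We do not claim to exhibit a single domain whose arrival time lies outside $W^{3,s}$.

\section{Preliminaries}\label{sec:prelim}

Fix a speed $F$ and a $q$-pinching cone $\Gamma_0$, where for now $1\le q\le n$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$, $F$ and $\Gamma_0$. By homogeneity and compactness, on $\Gamma_0\setminus\{0\}$ the functions $F$, $\tr$ and $|\cdot|$ are comparable, $c\,\mathrm I\le\dot F\le C\,\mathrm I$, and $|\ddot F|\le C/F$.

Set $\cL=\dot F^{ij}\nabla_i\nabla_j$, $|A|_F^2=\dot F^{ij}(A^2)_{ij}$ and $\langle v,w\rangle_F=\dot F^{ij}v_iw_j$. Solutions of \eqref{eq:flow} satisfy (see \cite{An94})
\begin{equation}\label{eq:evolve}
\begin{gathered}
\partial_t\,d\mu=-FH\,d\mu,\qquad(\partial_t-\cL)F=|A|_F^2F,\\
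(\nabla_t-\cL)A_{ij}=|A|_F^2A_{ij}+\ddot F(\nabla_iA,\nabla_jA),
\end{gathered}
\end{equation}
where $\nabla_t$ is the covariant time derivative. We also need Simons' identity,
\begin{equation}\label{eq:simons}
\nabla_{(i}\nabla_{j)}A_{kl}-\nabla_{(k}\nabla_{l)}A_{ij}=S(A)_{ijkl},\qquad S(W):=W\otimes W^2-W^2\otimes W .
\end{equation}

We begin with the gradient term. Decompose
\[
\nabla_iA=v_iA+T_i,\qquad v=\nabla\log|A|,\qquad\langle T_i,A\rangle=0,
\]
so that $|\nabla A|^2=|v|^2|A|^2+|T|^2$.

\begin{lem}[Cf. {\cite[Lemma 2.3]{Hu84}} and {\cite[\S2]{La}}]\label{lem:kato}
Suppose that $A\in\Gamma_0\setminus\{0\}$ at some point. If $q\ge2$, or if $\nabla_nA_{nn}=0$ in a principal frame, then $|\nabla A|\le C|T|$ at that point.
\end{lem}

\begin{proof}
For $i\ne j$, the Codazzi identity $\nabla_iA_{jj}=\nabla_jA_{ij}$ reads
\[
v_i\kappa_j+(T_i)_{jj}=(T_j)_{ij}
\]
in a principal frame. Hence $|v_i||\kappa_j|\le2|T|$. If $q\ge2$, then $\Gamma_0$ contains no matrix of rank one. So at least two eigenvalues satisfy $|\kappa_j|\ge c|A|$, and $|v||A|\le C|T|$ follows.

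In the second case, we use $\kappa_n\ge H/n\ge c|A|$. The inequality above controls $v_i$ for $i<n$, and the identity $0=v_n\kappa_n+(T_n)_{nn}$ controls $v_n$.
\end{proof}

The weight in the monotonicity formula will be built from a function $\psi$ satisfying
\begin{equation}\label{eq:psi}
|\psi|\le\Lambda,\qquad(\partial_t-\cL)\psi\le-\gamma\frac{|\nabla A|^2}{F^2}+\Lambda|\nabla\psi|^2
\end{equation}
for some positive constants $\gamma$ and $\Lambda$. Similar functions are used for pinching estimates in \cite{La,LL}.

\begin{lem}\label{lem:psi}
If $q\ge2$, there is a smooth $O(n)$-invariant function of $A$, homogeneous of degree zero, which satisfies \eqref{eq:psi} along every solution with curvature in $\Gamma_0$. The constants depend only on $n$, $F$ and $\Gamma_0$.
\end{lem}

\begin{proof}
If $F$ is concave, set $G=H+|A|$ and take the upper signs below. Otherwise set $G=bH-|A|$, with $b\ge1$ so large that $G\ge|A|$ on $\Gamma_0$, and take the lower signs. In both cases $G$ is comparable to $F$, and $\dot G\ge0$. By \eqref{eq:evolve},
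\[
(\partial_t-\cL)G=|A|_F^2G+\dot G^{ij}\ddot F(\nabla_iA,\nabla_jA)\mp\frac{\dot F^{ij}\langle T_i,T_j\rangle}{|A|}.
\]
Lemma \ref{lem:kato} and the sign of $\ddot F$ give
\[
\pm\big((\partial_t-\cL)G-|A|_F^2G\big)\le-c\frac{|\nabla A|^2}{F}.
\]
Thus $\psi=\pm\log(G/F)$ is bounded and satisfies
\[
(\partial_t-\cL)\psi\le-c\frac{|\nabla A|^2}{F^2}+\langle\nabla\psi,\nabla\log(FG)\rangle_F .
\]
Since $|\nabla\log(FG)|\le C|\nabla A|/F$, Young's inequality gives \eqref{eq:psi}.
\end{proof}

Next we consider the zero order term in the evolution of $F^q\,d\mu$, namely
\[
R:=q|A|_F^2-FH .
\]

\begin{prop}[Critical Poincar\'e inequality]\label{prop:poincare}
On a hypersurface with curvature in $\Gamma_0\setminus\{0\}$, every non-negative, compactly supported Lipschitz function $f$ satisfies
\[
\int fR\,d\mu\le C\int\Big(f\frac{|\nabla A|^2}{F^2}+|\nabla f|\frac{|\nabla A|}{F}\Big)d\mu .
\]
\end{prop}

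\begin{proof}
We use the two contractions
\begin{align*}
|S|^2&=\sum_{i,j}\kappa_i^2\kappa_j^2(\kappa_i-\kappa_j)^2,\\
Z:=\langle\mathrm I\otimes A,S\rangle&=\sum_{i<j}\kappa_i\kappa_j(\kappa_i-\kappa_j)^2 .
\end{align*}
The second is the one used in \cite{Hu84}, and the first is the one used in \cite{BH,La}. We claim that there are constants $a\in\R$ and $b>0$ such that
\begin{equation}\label{eq:algebra}
R\le a\frac{Z}{H^2}+b\frac{|S|^2}{H^4}\qquad\text{on }\Gamma_0\setminus\{0\}.
\end{equation}

By homogeneity, we may work on the compact set of (unordered) eigenvalue vectors of elements of $\Gamma_0$ with $H=1$. On this set $S$ vanishes at only finitely many points, each of which is cylindrical of some rank $j\ge q$. At such a point, with non-zero eigenvalue $\lambda$, Euler's identity gives $|A|_F^2=\lambda F$. Hence
\[
R=(q-j)\lambda F\qquad\text{and}\qquad Z=0 .
\]
If $j>q$, then $R-aZ/H^2$ is negative near the point, whatever the value of $a$.

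If $j=q$, write the nearby eigenvalue vectors, up to a permutation, as
\[
(x_1,\dots,x_{n-q},\lambda+y_1,\dots,\lambda+y_q),\qquad\sum_iy_i=0,
\]
and put $\delta^2=|x|^2+|y|^2$. The function $R$ is smooth, symmetric and homogeneous of degree two, and it vanishes when $\delta=0$. By symmetry, its linear part involves only $\sum x_i$ and $\sum y_i=0$. So there is a constant $c_1$ such that
\[
R=c_1\lambda\sum_ix_i+O(\delta^2).
\]
The formulae for $Z$ and $|S|^2$ give
\[
\frac Z{H^2}=\frac\lambda q\sum_ix_i+O(\delta^2)\qquad\text{and}\qquad|S|^2\ge c\,\delta^2
\]
for small $\delta$. Take $a=qc_1$ (or $a=0$ if $q=n$, or if rank $q$ does not occur). Then $R-aZ/H^2\le C|S|^2$ near these points.

Outside neighbourhoods of the cylindrical points, $|S|$ has a positive lower bound. Taking $b$ large proves \eqref{eq:algebra}.

We can write \eqref{eq:algebra} as $R\le\langle B,S\rangle$, where
\[
B=aH^{-2}\,\mathrm I\otimes A+bH^{-4}S .
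\]
This tensor is smooth and homogeneous of degree $-1$ in $A$, so $|B|\le C/F$ and $|\nabla B|\le C|\nabla A|/F^2$. Substituting \eqref{eq:simons} and integrating by parts, we obtain
\[
\int fR\,d\mu\le\int\langle fB,S\rangle\,d\mu\le C\int|\nabla(fB)||\nabla A|\,d\mu .
\]
The proposition follows.
\end{proof}

In the rest of this section, $F=H$, the domain $\Omega$ is as in Theorem \ref{thm:weak}, and constants depend on $n$, $\alpha$ and $\beta$. We use the following known facts about the level set flow.

\begin{enumerate}
\item[(L1)] The function $u$ is $C^{1,1}$ and is smooth on $\overline\Omega\setminus\Sigma$, where its level sets move by mean curvature with $H=1/|Du|$ and $\nu=-Du/|Du|$ \cite{CM16}. The set $\Sigma$ is a compact subset of $\Omega$ of Hausdorff dimension at most $n-1$ \cite{Wh}.
\item[(L2)] Every $M_t$ is $\alpha$-noncollapsed \cite[Theorem 1.5]{HK} and satisfies $\kappa_1+\dots+\kappa_k\ge\beta H$ at its regular points \cite{CHN,HK}.
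\item[(L3)] There are constants $\rho>0$ and $C_j$, depending only on $n$, $\alpha$ and $j$, with the following property \cite[Theorem 1.8]{HK}. If $x\in M_t$, $H(x)\le1/r$ and $r^2\le t$, then the flow is smooth in $B_{\rho r}(x)\times(t-\rho^2r^2,t]$ and satisfies $|\nabla^jA|\le C_jr^{-j-1}$ there for all $j\ge0$.
\end{enumerate}

By (L2), the curvature at regular points lies in the $q$-pinching cone
\[
\Gamma_0=\big\{\kappa_1+\dots+\kappa_k\ge\beta H,\ \ |A|\le\sqrt n\,H/\alpha\big\}.
\]
By (L1), the coarea formula takes the form $dx=H\,d\mu\,dt$.

The \emph{inscribed curvature} $\ok(x)$ at a regular point $x\in M_t$ is the reciprocal of the radius of the largest ball in $\{u\ge t\}$ tangent to $M_t$ at $x$. As in \cite{An12,ALM},
\[
\ok(x)=\sup_{y\in M_t\setminus\{x\}}k(x,y),\qquad k(x,y):=\frac{2\langle x-y,\nu(x)\rangle}{|x-y|^2}.
\]
We have $H/n\le\kappa_n\le\ok\le H/\alpha$. If $\ok(x)>\kappa_n(x)$, then the supremum is attained at some $y\ne x$. In that case Brendle \cite{Br}, refining \cite{ALM}, showed that every smooth function $f$ which touches $\ok$ from above at $(x,t)$ satisfies
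\begin{equation}\label{eq:brendle}
(\partial_t-\Delta)f\le|A|^2f-2\sum_i\frac{(\nabla_if)^2}{f-\kappa_i}
\end{equation}
there. The proof is a computation at the pair of points $(x,y)$, so it requires the flow to be smooth only near those two points.

\begin{lem}\label{lem:inscribed}
On $\Omega\setminus\Sigma$, the function $\ok$ is locally semiconvex in space-time. Almost everywhere,
\[
(\partial_t-\Delta)\ok\le|A|^2\ok-E,\qquad E:=\begin{cases}c|\nabla\ok|^2/H&\text{if }\ok>\kappa_n,\\0&\text{if }\ok=\kappa_n.\end{cases}
\]
Wherever $\ok=\kappa_n$, we have $\nabla_nA_{nn}=0$ in a principal frame.
\end{lem}

\begin{proof}
Let $B_\varrho(z)$ be the largest inscribed ball at $x\in M_t$, so that $\varrho\ge\alpha/H(x)$. Comparison with a shrinking sphere gives
\[
u\ge t+\frac{\varrho^2-|\cdot-z|^2}{2n}\qquad\text{on }B_\varrho(z).
\]
Therefore every point $y\in M_t\cap\partial B_\varrho(z)$ satisfies $|Du(y)|\ge\varrho/n\ge\alpha/(nH(x))$. In particular, such points are regular.

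Fix a regular point $x_0\in M_{t_0}$. Let $N$ be a relatively compact open subset of $M_{t_0}\setminus\Sigma$ which contains $x_0$ and all points of $M_{t_0}$ with $|Du|\ge\alpha/(2nH(x_0))$. Let $X(\cdot,t)$ be its evolution for $t$ near $t_0$. By continuity of $Du$ and the previous paragraph, for $(\xi,t)$ near $(x_0,t_0)$ we have
\[
\ok(X(\xi,t))=\sup_{\eta\in N\setminus\{\xi\}}k\big(X(\xi,t),X(\eta,t)\big).
\]
For $\eta$ away from $x_0$, the functions on the right are uniformly $C^2$ in $(\xi,t)$. For $\eta$ near $x_0$, write $\eta=\xi+s\omega$ in local coordinates, with $|\omega|=1$. The numerator and denominator of $k$ are then $s^2$ times smooth functions of $(\xi,t,s,\omega)$, and the second of these is positive. So these functions are also uniformly $C^2$ in $(\xi,t)$, for fixed $(s,\omega)$. Hence $\ok$ is locally semiconvex. By Alexandrov's theorem, it has a second order expansion almost everywhere.

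Consider a point at which such an expansion exists. If $\ok>\kappa_n$, apply \eqref{eq:brendle} to the Taylor polynomial plus a small positive definite quadratic, and use $\ok-\kappa_i\le CH$. If $\ok=\kappa_n$, extend $e_n$ to a unit field $e$ by radial parallel transport and by $\nabla_te=0$. Then $A(e,e)$ touches $\ok$ from below, and so
\[
(\partial_t-\Delta)\ok\le(\partial_t-\Delta)A(e,e)=|A|^2\ok .
\]

Finally, along the geodesic $\sigma$ with $\sigma(0)=x$ and $\sigma'(0)=e_n$,
\[
k(x,\sigma(s))=\kappa_n+\tfrac s3\nabla_nA_{nn}+O(s^2).
\]
If $\ok=\kappa_n$, this is at most $\kappa_n$ for both signs of $s$. Thus $\nabla_nA_{nn}=0$.
\end{proof}

\begin{lem}\label{lem:psiweak}
The function $\psi=\log\big((|A|+\ok)/H\big)$ is locally semiconvex on $\Omega\setminus\Sigma$ and satisfies \eqref{eq:psi} almost everywhere, with constants depending only on $n$, $\alpha$ and $\beta$.
\end{lem}

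\begin{proof}
Set $G=|A|+\ok$. Both $G$ and $\ok$ are comparable to $H$, so $\psi$ is bounded. It is locally semiconvex because $G$ is. Since $(\partial_t-\Delta)|A|=|A|^3-|T|^2/|A|$, Lemma \ref{lem:inscribed} gives
\begin{equation}\label{eq:psiweak}
(\partial_t-\Delta)\psi\le-\frac1G\Big(\frac{|T|^2}{|A|}+E\Big)+|\nabla\psi|^2+2\langle\nabla\psi,\nabla\log H\rangle
\end{equation}
almost everywhere. We claim that, almost everywhere,
\begin{equation}\label{eq:coercive}
\frac{|\nabla A|^2}{H^2}\le C\Big(\frac{|T|^2}{H^2}+\frac EH+|\nabla\psi|^2\Big).
\end{equation}
Where $\ok=\kappa_n$, this follows from Lemmas \ref{lem:kato} and \ref{lem:inscribed}. Where $\ok>\kappa_n$, we use $\nabla_i|A|=|A|v_i$ and $\nabla_iH=Hv_i+\tr T_i$ to write
\[
\nabla_i\psi=-\frac{\ok}{G}v_i+\frac{\nabla_i\ok}{G}-\frac{\tr T_i}{H}.
\]
Since $\ok/G\ge c$, this bounds $|v|^2$ by the right side of \eqref{eq:coercive}, and the claim follows. Now combine \eqref{eq:psiweak} and \eqref{eq:coercive} with Young's inequality.
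\end{proof}

\section{Proof of Theorem \ref{thm:mono}}\label{sec:mono}

We prove a localized and truncated inequality, which will also be used for the level set flow. For $0<K<\infty$, define
\[
\varphi_K(s)=\frac{s^q}{(1+s/K)^{q+1}},\qquad\epsilon_K(s)=\frac{(q+1)s}{K+s},
\]
and set $\varphi_\infty(s)=s^q$ and $\epsilon_\infty=0$. Then, uniformly in $K$,
\begin{equation}\label{eq:phi}
\frac{s\varphi_K'}{\varphi_K}=q-\epsilon_K\in[-1,q],\qquad\frac{s^2|\varphi_K''|}{\varphi_K}\le C(n).
\end{equation}

\begin{prop}\label{prop:local}
Let $1\le q\le n$. Consider a smooth, possibly incomplete, solution of \eqref{eq:flow} with curvature in a $q$-pinching cone $\Gamma_0$. Let $\psi$ be locally semiconvex in space-time and satisfy \eqref{eq:psi} almost everywhere. There are constants $p$ and $C$, depending only on $n$, $F$, $\Gamma_0$, $\gamma$ and $\Lambda$, such that for every $K\in(0,\infty]$ the function $\Phi=\varphi_K(F)e^{p\psi}$ satisfies
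\begin{align*}
\frac d{dt}\int\zeta^2\Phi\,d\mu\le{}&-\int\zeta^2\Phi\Big(\frac{|\nabla A|^2}{F^2}+\epsilon_K(F)|A|_F^2\Big)d\mu\\
&+C\int\Phi\big(|\nabla\zeta|^2+\zeta|\partial_t\zeta|\big)d\mu
\end{align*}
for almost every $t$. Here $\zeta\ge0$ is any smooth function whose support is compact over compact time intervals.
\end{prop}

\begin{proof}
Write
\[
a=|\nabla A|/F,\qquad b=p|\nabla\psi|,
\]
and choose $\lambda>0$ such that $\dot F\ge\lambda\mathrm I$ on $\Gamma_0\setminus\{0\}$. It is essential that the constants $C$ below do not depend on $p$ or $K$.

If $p\ge2\Lambda/\lambda$, then \eqref{eq:psi} gives
\[
(\partial_t-\cL)e^{p\psi}\le e^{p\psi}\big(-p\gamma a^2-\tfrac\lambda2b^2\big).
\]
By \eqref{eq:evolve} and \eqref{eq:phi},
\[
(\partial_t-\cL)\varphi_K(F)\le\varphi_K(F)\big((q-\epsilon_K)|A|_F^2+Ca^2\big),
\]
and $|\nabla\varphi_K(F)|\le C\varphi_K(F)a$. It follows that $|\nabla\Phi|\le C\Phi(a+b)$ and that
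\begin{equation}\label{eq:pointwise}
(\partial_t-\cL-FH)\Phi\le\Phi\big(R-\epsilon_K|A|_F^2-p\gamma a^2-\tfrac\lambda2b^2+C(a^2+ab)\big)
\end{equation}
almost everywhere.

The function $\Phi$ is locally semiconvex, so the singular part of its Hessian is non-negative. Since $\dot F>0$ and $|\nabla\dot F|\le Ca$, the pointwise value of $\cL\Phi$ satisfies
\begin{equation}\label{eq:parts}
\begin{aligned}
\int\zeta^2\cL\Phi\,d\mu&\le-\int\nabla_i(\zeta^2\dot F^{ij})\nabla_j\Phi\,d\mu\\
&\le C\int\Phi\,(a+b)\big(\zeta^2a+\zeta|\nabla\zeta|\big)d\mu .
\end{aligned}
\end{equation}
Proposition \ref{prop:poincare}, applied to $f=\zeta^2\Phi$, gives
\begin{equation}\label{eq:reaction}
\int\zeta^2\Phi R\,d\mu\le C\int\Phi\,a\big(\zeta^2(a+b)+\zeta|\nabla\zeta|\big)d\mu .
\end{equation}

The integral $\int\zeta^2\Phi\,d\mu$ is locally Lipschitz in $t$, with derivative
\[
\int\big(\zeta^2(\partial_t-FH)\Phi+2\zeta\,\partial_t\zeta\,\Phi\big)d\mu .
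\]
We insert \eqref{eq:pointwise}, \eqref{eq:parts} and \eqref{eq:reaction}, and estimate the error terms by
\[
C\big(\zeta^2(a^2+ab)+(a+b)\zeta|\nabla\zeta|\big)\le\tfrac\lambda2\zeta^2b^2+C'\big(\zeta^2a^2+|\nabla\zeta|^2\big).
\]
The terms involving $b$ cancel. Since $C'$ does not depend on $p$, we may choose $p\ge2\Lambda/\lambda$ with $p\gamma\ge C'+1$. This proves the proposition.
\end{proof}

To prove Theorem \ref{thm:mono}, take $\psi$ from Lemma \ref{lem:psi}, $K=\infty$ and $\zeta\equiv1$. Then $\Phi=F^qe^{p\psi}$ is a smooth function of $A$, homogeneous of degree $q$ and comparable to $|A|^q$, and
\[
\frac d{dt}\int\Phi\,d\mu\le-\int\Phi\frac{|\nabla A|^2}{F^2}\,d\mu .
\]
This is the first assertion. Integrating in time gives \eqref{eq:main}.\qed

\section{Proof of Theorem \ref{thm:weak}}\label{sec:weak}

We apply Proposition \ref{prop:local} to the regular part of the level set flow, with $\psi$ from Lemma \ref{lem:psiweak} and with $K<\infty$. The regular part need not be a product $M^n\times I$. This does not matter, since the proposition uses only local identities and integration by parts against compactly supported functions.

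Let $\chi$ be a smooth non-increasing function with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Set $\zeta_j=\chi(H/j)$. Its support lies in $\{|Du|\ge1/(2j)\}$, which is a compact subset of $\overline\Omega\setminus\Sigma$. Its derivatives vanish outside
\[
U_j=\{j\le H\le2j\}.
\]
The flow is smooth for a short time, so $u\ge H^{-2}$ on $U_j$ once $j$ is large. Then (L3), with $r=1/H$, gives $|\nabla H|\le CH^2$ and $|\partial_tH|=|\Delta H+|A|^2H|\le CH^3$ on $U_j$. Since $\Phi\le CK^{q+1}/H$, we obtain
\begin{align*}
\int_0^\infty\!\!\int_{M_t}\Phi\big(|\nabla\zeta_j|^2+\zeta_j|\partial_t\zeta_j|\big)d\mu\,dt&\le CK^{q+1}\int_0^\infty\!\!\int_{M_t\cap U_j}H\,d\mu\,dt\\
&=CK^{q+1}|U_j| .
\end{align*}
The right side tends to zero as $j\to\infty$, because $\Omega$ has finite volume.

Integrate the inequality of Proposition \ref{prop:local} over $[t_0,t]$, let $t_0\downarrow0$, and then let $j\to\infty$. By monotone convergence and the bound $|\psi|\le\Lambda$, for every $t\ge0$ we get
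\begin{multline}\label{eq:truncated}
\int_{M_t}\varphi_K(H)\,d\mu+\int_0^t\!\!\int_{M_s}\varphi_K(H)\Big(\frac{|\nabla A|^2}{H^2}+\epsilon_K(H)|A|^2\Big)d\mu\,ds\\
\le C\int_{\partial\Omega}H^q\,d\mu ,
\end{multline}
with $C$ independent of $K$. As $K\to\infty$, $\varphi_K(H)$ increases to $H^q$. Since $|A|\le CH$, this proves the first two bounds.

For the third, take $K=1/r$. Where $H\ge K$, we have
\[
\varphi_K(H)\,\epsilon_K(H)\,|A|^2\ge cK^{q+1}H .
\]
By the coarea formula, \eqref{eq:truncated} therefore bounds $r^{-q-1}|\{0<|Du|\le r\}|$. Since $|\Sigma|=0$, the proof is complete.\qed

\section{The arrival time}\label{sec:arrival}

We first show that $D^3u$ is controlled by the derivatives of $A$, with no term of order zero. Fix $\theta>0$, and allow constants to depend on it. At a regular point with $u\ge\theta|Du|^2$, we may apply (L3) with $r=\min\{1,\sqrt\theta\}/H$. This gives
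\begin{equation}\label{eq:derivs}
|\nabla^jA|\le C_jH^{j+1}\qquad\text{for all }j\ge0 .
\end{equation}

\begin{lem}\label{lem:third}
At every regular point with $u\ge\theta|Du|^2$,
\begin{equation}\label{eq:third}
|D^3u|\le C\sum_{j=1}^4H^{-j}|\nabla^jA| .
\end{equation}
\end{lem}

\begin{proof}
Let $D_t=-HD_\nu$ be the ambient derivative along the flow lines, and extend $A$ by zero in the normal direction. Write $v\odot w=v\otimes w+w\otimes v$. For a tangent vector $e$,
\begin{align*}
D_e\nu&=Ae,&D_eA&=\nabla_eA-\nu\odot A^2e,\\
D_t\nu&=\nabla H,&D_tA&=\nabla_tA-\nu\odot A\nabla H .
\end{align*}
Differentiating $Du=-\nu/H$ and using \eqref{eq:evolve}, we find $D^2u=P+Q$, where
\[
P=-\frac AH-\frac{|A|^2}{H^2}\,\nu\otimes\nu,\qquad Q=\frac{\nu\odot\nabla H}{H^2}-\frac{\Delta H}{H^3}\,\nu\otimes\nu .
\]

Recall the standard equations
\begin{equation}\label{eq:higher}
(\nabla_t-\Delta)\nabla^jA=\sum_{i_1+i_2+i_3=j}\nabla^{i_1}A*\nabla^{i_2}A*\nabla^{i_3}A .
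\end{equation}
They show that every term of $DQ$ contains a factor $\nabla^jA$ with $1\le j\le4$. By \eqref{eq:derivs} and scaling, $|DQ|$ is bounded by the right side of \eqref{eq:third}.

For $P$, we compute
\[
D_eP=-\nabla_e\Big(\frac AH\Big)-\nabla_e\Big(\frac{|A|^2}{H^2}\Big)\nu\otimes\nu+\frac{\nu\odot(HA^2-|A|^2A)e}{H^2}.
\]
The trace of \eqref{eq:simons} gives $HA^2-|A|^2A=\Delta A-\nabla^2H$, so $D_eP$ obeys the required bound. Finally, every term of $D_tP$ contains either $\nabla H$ or
\[
\nabla_t\Big(\frac AH\Big)=\frac{\Delta A}H-\frac{A\,\Delta H}{H^2}.
\]
So $D_\nu P=-H^{-1}D_tP$ obeys it as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sobolev}]
Let $x\in M_t$ be a regular point with $t\ge\theta|Du(x)|^2$, and put $r=1/H(x)$. Let $V$ be the set swept out by the geodesic ball of radius $\sigma r$ about $x$ in $M_t$, when it is followed backwards along the flow for time $\sigma^2r^2$. By (L3), we can choose $\sigma=\sigma(n,\alpha,\theta)>0$ so that this piece of the flow is a smooth graph with scale invariant bounds on all derivatives, and so that
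\[
\frac1{2r}\le H(y)\le\frac2r\quad\text{and}\quad|x-y|\le\frac1{H(y)}\qquad\text{for all }y\in V .
\]

By \eqref{eq:higher}, $\nabla A$ satisfies the linear system $(\nabla_t-\Delta)\nabla A=A*A*\nabla A$. After rescaling by $r^{-1}$, its coefficients and their derivatives are bounded on $V$. Interior parabolic estimates therefore give
\[
\sum_{j=1}^4r^{2j}|\nabla^jA|^2(x)\le Cr^{-n}\iint_V|\nabla A|^2\,d\mu\,dt .
\]
By \eqref{eq:third} and \eqref{eq:derivs}, we also have $|D^3u|(x)\le C/r$. Using this for $q-1$ of the factors, and \eqref{eq:third} for the other two, we obtain
\begin{align*}
|D^3u|^{q+1}(x)&\le Cr^{1-q-n}\int_V\frac{|\nabla A|^2}{H}\,dy\\
&\le C\int_{\{y\in\Omega\setminus\Sigma\,:\,|x-y|\le1/H(y)\}}H^{n+q-2}|\nabla A|^2\,dy .
\end{align*}
Integrate in $x$ and exchange the order of integration. For fixed $y$, the points $x$ which contribute lie in a ball of volume $CH(y)^{-n-1}$. Hence
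\begin{align*}
\int_{\{u\ge\theta|Du|^2\}\setminus\Sigma}|D^3u|^{q+1}\,dx&\le C\int_{\Omega\setminus\Sigma}H^{q-3}|\nabla A|^2\,dy\\
&=C\int_0^\infty\!\!\int_{M_t}H^{q-2}|\nabla A|^2\,d\mu\,dt .
\end{align*}
Theorem \ref{thm:weak} bounds this by the right side of \eqref{eq:sobolev}.

For small $\tau>0$, the function $u$ is smooth on the compact set $\{u\le\tau\}$. Since $Du$ is bounded, the remainder of $\Omega$ lies in $\{u\ge\theta|Du|^2\}$ for some $\theta>0$. Thus $D^3u\in L^{q+1}(\Omega\setminus\Sigma)$.

It remains to cross $\Sigma$. By (L1), the weak Hessian $D^2u$ is bounded, and $\Sigma$ is closed with $\mathcal H^n(\Sigma)=0$. So almost every line parallel to a coordinate axis misses $\Sigma$, and $D^2u$ is smooth along such lines. It follows that $D^2u\in W^{1,q+1}(\Omega)$, with weak derivative equal to the classical one. This proves the second assertion and \eqref{eq:sobolev}. The first assertion is the case $k=n$.
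\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Put $m=k-1$, and write points of $\R^{n+1}$ as $(y,z)\in\R^{q+1}\times\R^m$. Fix a smooth convex function $g$ with $g=0$ on $(-\infty,0]$ and $g(1)=1$. Define
\[
\Omega_\ell=\big\{|y|^2+g(|z|-\ell)<1\big\}.
\]
On $\partial\Omega_\ell$, the gradient of the defining function has length bounded above and below, independently of $\ell$. Its Hessian is non-negative, is uniformly bounded, and equals $2\,\mathrm I$ on $\R^{q+1}$. Each tangent space meets $\R^{q+1}$ in dimension at least $q$. Hence $\kappa_1\ge0$, $\kappa_k\ge c$ and $\kappa_n\le C$. Together with Blaschke's rolling theorem, this gives the uniform bounds in the statement. Also, $|\partial\Omega_\ell|\le C\ell^m$.

By \cite{Hu84}, the flow remains smooth and convex until it shrinks to a point, which by symmetry is the origin. So $u_\ell$ is smooth, with non-zero gradient, away from the origin. It is invariant under $O(q+1)\times O(m)$ and has convex superlevel sets, so it is non-increasing in $|z|$. Comparison with a cylinder and with inscribed unit spheres gives
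\[
u_\ell\le\frac1{2q}\ \text{ on }\Omega_\ell,\qquad u_\ell\ge\tau:=\frac3{8n}\ \text{ on }E_\ell:=\Big\{|y|<\frac12,\ \frac\ell4<|z|<\frac\ell2\Big\}.
\]
Monotonicity in $|z|$ then yields $\int_{E_\ell}|D_zu_\ell|\,dx\le C\ell^{m-1}$.

Suppose that $s>q+1$ and that $\int_{E_\ell}|D^3u_\ell|^s\,dx\le C\ell^m$ along some sequence $\ell\to\infty$. Let $B=\{|y|<1/2\}$. For large $\ell$, the set $E_\ell$ contains at least $c\ell^m$ disjoint translates of $B\times(0,1)^m$ in the $z$ directions. On one of them,
\[
\int|D^3u_\ell|^s\,dx\le C\qquad\text{and}\qquad\int|D_zu_\ell|\,dx\le C/\ell .
\]
Translate this set back to $B\times(0,1)^m$. A subsequence of the translated functions converges, weakly in $W^{3,s}$ and strongly in $W^{2,s}$, to a function $w$. The limit is independent of $z$ and radial in $y$. Since $s>q+1=\dim B$, we have $w\in C^2(B)$.

For the same reason, for every $\varepsilon>0$ and $f\in W^{1,s}(B)$,
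\[
|f(0)|\le\varepsilon\|Df\|_{L^s(B)}+C_\varepsilon\|f\|_{L^s(B)} .
\]
Applying this on each slice $B\times\{z\}$ shows that $D^2u_\ell\to D^2w$ in $L^s(\{0\}\times(0,1)^m)$.

Equation \eqref{eq:arrival} says that the trace of $D^2u_\ell$ over $(Du_\ell)^\perp$ is $-1$. On $\{y=0\}$, the gradient is non-zero and lies in $\R^m$, so
\[
|\Delta_yu_\ell+1|\le m|D_z^2u_\ell| .
\]
In the limit, $\Delta w(0)=-1$. Since $w$ is radial, $D_y^2w(0)=-\mathrm I/(q+1)$.

In particular, $Dw\ne0$ for small $y\ne0$. There we may pass to the limit almost everywhere in \eqref{eq:arrival}. Writing $w$ as a function of $\varrho=|y|$, this gives $qw'(\varrho)/\varrho=-1$ for small $\varrho>0$. Hence $D_y^2w(0)=-\mathrm I/q$, a contradiction.
\end{proof}

\end{document}
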